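# How Costly Is Stability in Undirected Multicast Games?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study fair cost-sharing connection games in which the network is undirected and all $n$ agents connect to a common root. Each agent selects a path, and the users of an edge split its cost evenly. The published bounds place the price of stability of these *multicast* games between the constant $1.862$ and $O(\log\log n)$. We prove that it is $\Theta(\log\log n)$. The lower bound has two parts. First, we construct a network in which a hierarchy of groups, each taking a path that is shortest by a constant margin, forms an expensive tree. Second, we add auxiliary agents whose presence forces these paths in every Nash equilibrium. The auxiliary agents are shared among many copies of the network, so their own cost is negligible.

**Keywords:** cost-sharing games, network design games, multicast games, price of stability, undirected networks

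## 1 Introduction

When self-interested agents build a network together, a coordinator may propose a solution but cannot impose it. The best the coordinator can do is to propose the cheapest Nash equilibrium (NE). The ratio between its cost and the optimal cost is the *price of stability* (PoS).

Under fair cost sharing, the PoS in directed networks is exactly the harmonic number $H_n$ [1]. Undirected networks have proved much harder. Even when all agents connect to one root, the published lower bounds are small constants. Determining the PoS in this case has been described as the main open problem of the area [8]. A growing lower bound must overcome two obstacles.

**An expensive tree.** Rosenthal's potential charges an edge its cost times roughly the logarithm of its number of users. Its minimizer is a NE, so the minimizer must be expensive. This suggests placing groups of rapidly decreasing sizes along a line and offering each a private path that is slightly shorter than the line. However, the private paths of small groups are then shortcuts for large groups, and the savings compound from level to level. To obtain $\Omega(\log\log n)$ levels, each path must be shorter by a constant factor without creating a shortcut.

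**Excluding all other trees.** Consider $k\ge2$ agents who choose between two parallel edges of costs $1$ and $2$. It is a NE for all of them to use the second edge. In the same way, a large group is stable on almost any route, including the optimal line. A lower bound must destabilize all these profiles by unilateral deviations alone. Auxiliary agents can prepare a new route for a group, but they cost far more than the route itself.

### 1.1 Our Results

We construct $n$-agent undirected multicast games in which every NE costs $\Omega(\log\log n)$ times the optimum (Theorem 5.1). This matches the upper bound of Mamageishvili [13], so the PoS is $\Theta(\log\log n)$. We do not optimize constants.

| Games | Lower bound | Upper bound |
|---|---|---|
| Directed multicast | $H_n$ [1] | $H_n$ [1] |
| Undirected broadcast | $20/11$ [3] | $O(1)$ [4] |
| Undirected multicast | $1.862$ [3], now $\Omega(\log\log n)$ (*) | $O(\log\log n)$ [13] |

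*Table 1: Bounds on the PoS. The new bound is marked (\*).*

**The network.** Each private path begins with a short zigzag. Smaller groups attach to the zigzag at points that lean toward them. This gives them a constant margin and shortens no route along the line (Section 3).

**The auxiliary agents.** Agents who profit from a group's detour induce other agents to load the intended path, until the detour becomes unstable. The same agents serve many copies of the network, and an error-correcting code keeps them working on a single copy (Sections 4 and 5).

### 1.2 Related Work

Fair connection games and the bound $H_n$ are due to Anshelevich et al. [1]. In undirected *broadcast* games every node hosts an agent. For these games, the bounds of Fiat et al. [7] and of Lee and Ligett [11] were improved to a constant by Bilò, Flammini and Moscardelli [4]. Freeman, Haney and Panigrahi [8] extended the constant bound to quasi-bipartite graphs. The lower bounds $20/11$ and $1.862$ are due to Bilò et al. [3].

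For multicast games, Li [12] proved an upper bound of $O(\log n/\log\log n)$. Mamageishvili [13] recently showed that every potential minimizer costs at most $2\ln H_n+13$ times the optimum. Kawase and Makino [10] showed that potential minimizers can cost $\Omega(\sqrt{\log\log n})$ times the optimum. Their games are broadcast games, so they also have cheap equilibria.

With edge capacities, the bound $H_n$ is tight even for symmetric undirected games [6]. Feldman and Geri [5] studied strong equilibria in that setting. Our games have no capacities.

Several of our ingredients are classical. Inserting terminals level by level resembles the online Steiner tree lower bound of Imase and Waxman [9]. The zigzag is the geometric strategy for search on a line [2]. Our hubs use the one-by-one unraveling of the $H_n$ example in [1], and the code is a Reed–Solomon code [14].

## 2 Model and Preliminaries

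### 2.1 Multicast Games

A multicast game consists of an undirected graph with positive edge costs $c_e$, a root $r$, and $n$ agents located at nodes. Each agent chooses a simple path to $r$. The *load* $x_e$ is the number of agents who use $e$, and each of them pays $c_e/x_e$. The social cost is the total cost of the edges in use. A NE is a profile in which no agent can lower her cost by changing her path. One always exists [15].

The *price* of a walk for an agent is the sum of $c_e/(1+x'_e)$ over its edges, where $x'_e$ counts the other users of $e$. In a NE, what an agent pays from any point onward is at most the price of any walk from that point to $r$. The next fact is standard.

**Lemma 2.1.** *In a NE, two paths that share a node coincide from that node on. In particular, loads never decrease along a path.*

*Proof.* Let $Q,Q'$ be the two suffixes. The first agent does not gain by switching to $Q'$, so
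$$\sum_{e\in Q\setminus Q'}\frac{c_e}{x_e}\le\sum_{e\in Q'\setminus Q}\frac{c_e}{x_e+1}.$$
Adding the symmetric inequality gives $Q=Q'$. ∎

### 2.2 Conventions

We regard an edge as a segment whose length is its cost. Attaching something at an interior point means subdividing the edge there. When we discuss the base network, "node" and "edge" refer to it before such subdivisions.

Throughout, $J$ is a sufficiently large integer, $\eta=10^{-3}$ and $\varepsilon=10^{-5}$.

## 3 The Base Network

The *line* is the segment $[0,10^6\cdot3^J]$. Its two ends are merged into a node $o$, which is joined to $r$ by the *root edge*, of length $1$.

We insert *terminals* in levels $j=J,J-1,\dots,1$. The terminals of levels above $j$ cut the line into intervals, and each interval receives one terminal $u$ of level $j$. The *parent* of $u$ is the left end of the interval if $j$ is even, and the right end otherwise. The distance $y_u$ from $u$ to its parent is $4/9$ of the length of the interval. Thus $y_u\ge10^6$.

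The children $c$ of $u$ on the side of its parent have $y_c=\frac49(\frac{20}{81})^iy_u$ for $i=0,1,\dots$. Those on the other side have $y_c=\frac{25}{81}(\frac{20}{81})^iy_u$.

Each terminal $u$ has a new path, its *chord*. We describe it by a unit-speed walk on the real line, which gives each of its points an *abscissa*. Suppose that the parent $t$ is to the left of $u$; the other case is the mirror image. Put $a=\frac{25}{81}\eta y_u$. The walk starts at $u$, visits $u+a(-1/20)^i$ for $i=J+3,J+2,\dots,0$, and then moves left to $t+\eta y_u$.

The last point of the chord is its *foot*. We identify it with the first point of the chord of $t$ that has the same abscissa, or with $o$ if $t$ is an end of the line. Such a point exists by the formulas for $y_c$. The nodes of the base network are $r$, $o$, the terminals and the feet.

**Definition 3.1.** Let $u$ be a terminal of level $j$ with chord $B$. Let $T$ be the tree formed by the root edge and the chords of levels above $j$.

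- The *height* $h(x)$ of $x\in B$ is its distance from the foot along $B$. On $T$ we put $h=0$.
- The *cell* of $u$ consists of the interval in which $u$ was inserted and the chords of all terminals inside it, with $T$ removed.
- The *field* is the cell with $B$ removed.
- A *crossing* is a path with its interior in the field and its ends, possibly equal, in $B\cup T$.
- A *stub* is the open unit segment of a field edge next to an end in $B\cup T$.

The cells of one level are disjoint, and a path can leave a cell only by reaching $T$.

**Lemma 3.2.**

(a) *Every edge other than the root edge has length at least $10$. The total length of the chords is at least $0.44J$ times the length of the line.*

(b) *A crossing with ends $x,x'$ has length at least $(1+2\varepsilon)|h(x)-h(x')|+10$.*

*Proof.* Consecutive nodes on the line or on a chord differ in abscissa by more than $10$. A chord has length at least $(1-\eta)y_u$, and the values $y_u$ of one level sum to $4/9$ of the line. This proves (a), and also (b) when the ends coincide or both lie in $T$.

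Suppose that the ends are distinct points of $B\setminus T$. The lower one is the foot of a child $c$, at displacement $z=\eta y_c$ from $u$. Before the walk first reaches it, all turning points have displacement at most $20z$. Hence this foot is within distance $40z\cdot\frac{20}{19}+z\le y_c/20$ of $u$ along $B$, and $|h(x)-h(x')|\le y_c/20$. The same estimate, applied to the chord of $c$, shows that its last edge has length at least $0.9y_c$. The crossing contains that edge, so (b) holds.

Finally, let $x\in B\setminus T$ and $x'\in T$. Write $y=y_u$, let $X$ be the abscissa of $x$, and assume that the parent $t$ is on the left. Twice the total rightward movement of the walk is at most $2a\cdot\frac{20}{19}\le0.65\eta y$. Therefore $h(x)\le y$ and
$$h(x)\le X-(t+\eta y)+0.65\eta y.$$
If the crossing ends at $t$ or at the foot of a later child of $t$, its final abscissa is at most $t+\frac{20}{81}\eta y$. Its length is then at least $h(x)+0.1\eta y$. Otherwise it ends within $\eta y$ in abscissa of the other end of the interval, and its length is at least $(\frac54-2\eta)y$. Both bounds suffice, as $y\ge10^6$. ∎

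## 4 The Game

Put
$$C=10^6,\qquad D=C^{J+1},\qquad \rho=2^{D^{50}},\qquad k_j=2^{C^jD^{100}},\qquad K=k_{J+1}.$$
The base network has total length at most $D$. We place a *group* of $k_j$ *residents* at each terminal of level $j$, and $K$ residents, of level $J+1$, at $o$. Their total number is $n_0\le2K$.

The *cut points* of a chord are its nodes, the points whose height is a multiple of $1/5$, and the points of height $\rho^{-i}/5$ for $1\le i\le D^{52}$. They divide the chord into at most $2D^{52}$ *pieces*, each of length at most $1/5$. The lowest piece is shorter than $K^{-3}$. Every other piece has length at most $\rho$ times the height of its lower end.

### 4.1 Roles

All other agents are *helpers*. Each helper has a *role*, which specifies her *entry points* and a *threshold*: roughly, the most she will pay to travel from an entry point to $r$. There are five kinds of roles.

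- *Builders* load a chord from its foot upward.
- *Sensors* detect a detour and release the builders.
- *Riders* load the detour so heavily that its length does not matter to the sensors.
- *Scouts* find a copy of the network that contains a detour.
- *Clerks* record which copy was found.

Sensors and riders are called *probes*. Fix a level $j$ and write
$$k=k_j,\qquad L=\ln k,\qquad \kappa=k_{j-1}^2=k^{\varepsilon/5},\qquad M=k\,2^{D^{54}},\qquad N_i=k\rho D^{300i}.$$
Then $D^{100}\le L\le D^{101}$ and $M\le k_{j+1}$. For $i\le2D^{52}$ we have $N_i\le M/D^{102}$ and $H_{N_i}\le L+D^{54}$. Builders and probes are defined separately for each cell of level $j$.

**Builders.** Number the pieces of $B$ from the top. If piece $i$ has length $\ell$, it receives a *batch* of $N_i$ builders. Their entry points are $\ell/N_i$ apart, the highest at the top of the piece.

In addition, each cut point other than $o$ on the path in $T$ from the foot of $B$ to $o$ receives a batch of $N_1$ *relay* builders, who all enter at that point. For them we take $\ell=0$ and $i=1$.

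With $\delta=(\ell+D^{-60})/N_i$, the threshold of a builder is $\varphi=(1+\varepsilon/2)\delta L$.

**Riders.** Choose at most $10D$ disjoint open intervals of length $D^{-30}$ in the field, called *stations*. They lie at distance at least $1/100$ from all nodes and stubs, and every field path of length $1/2$ that avoids the stubs contains one.

Each station has riders $i=-M,\dots,M$, placed in this order. Put
$$\nu_i=k+10\kappa+|i|/D^4.$$
The distance from rider $i$ to the next rider away from the center is $4D/(L\nu_i)$. The whole row has length at most $9D^{59}/L$, and we place it in the middle third of the station.

Rider $i$ has threshold $d/\nu_i$, where $d\in[1,D]$ is the distance from her entry point to $T$. Her *width* is $w=2D/(L\nu_i)$. She is *inner* if $\nu_i\le kD^2$, and *central* if $i=0$.

**Sensors.** Each builder has one sensor, with threshold $(\varepsilon/2)\delta L$ and width $w=(1+2\varepsilon)\delta$. List the sensors in the order of their builders, from the root upward. The *value* of a sensor is the sum of the widths up to and including hers, plus $1/\rho$ for each earlier batch. There are at most $D^{53}$ batches. So if her builder enters at height $h$, then
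$$(1+2\varepsilon)h<\text{value}<(1+2\varepsilon)h+1.\tag{4.1}$$

Call the stubs, the stations and the open $D^{-30}$-neighborhoods of nodes *reserved*. Apart from the stubs, their total length is at most $D^{-28}$. For a field point $y$, let
$$\Psi(y)=\min_Q\big\{\text{unreserved length of }Q+(1+2\varepsilon)h(x)\big\},$$
where $Q$ ranges over paths through the field from $y$ to a point $x\in B\cup T$. Along the field, $\Psi$ is continuous, is constant on reserved parts, and has slope $\pm1$ elsewhere. The entry points of a sensor are the finitely many unreserved points at which $\Psi$ equals her value.

The *limit* of a rider is her threshold. The limit of a sensor is her threshold plus that of her builder, namely $(1+\varepsilon)\delta L$. The definitions give three properties.

- **(P1)** The limit of a probe is at most $d/(k+10\kappa)$, where $d$ is the distance from any of her entry points to $T$.
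- **(P2)** The thresholds of builders, and the limits of all probes except inner riders, are at most $1/(kD)$.
- **(P3)** A probe of width $w$ has limit at most $(1-\varepsilon/2)wL$. A path of length $s\le kw$ from one of her entry points stays inside one edge, and contains entry points of at most $1+s/w$ probes.

For a rider, the last claim holds because the next $k$ gaps in either direction are at least $w$, and the path stays in the station. For a sensor, $kw<1/\rho$. The path therefore reaches no node and no rider, and on it $\Psi$ ranges over an interval of length at most $s$, which contains no value from another batch.

**Scouts and clerks.** Level $j$ has $m=100\kappa$ scouts and $W$ clerks, where $W-3$ is the number of its probes in all cells. Both kinds are ranked $1,2,\dots$. Put $\Lambda=10W^2$ and $\Lambda'=10\Lambda m^2$.

A *hub* is a pendant edge whose free end is an entry point. The clerks have one hub, of cost $\Lambda$, attached at $o$. The scouts have a hub of cost $\Lambda'$ at the midpoint of every stub of level $j$. The thresholds of clerk $i$ and scout $i$ are, respectively,
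$$\frac\Lambda i+\frac1{n_0+i+5\kappa}\qquad\text{and}\qquad\frac{\Lambda'}i+\frac{2D}k.$$
In total, level $j$ has at most $k^{1.1}$ roles.

### 4.2 Sharing Helpers Among Copies

We partition the roles of each level into ordered *teams*, and call the first member of a team its *head*.

- (Scout $i+1$, clerk $i$) is a team for $i=1,2,3$. For these teams put $A=2\Lambda$.
- Each remaining clerk heads a team (clerk, rider) or (clerk, sensor, builder of that sensor). For these teams put $A=1$.
- Each remaining scout forms a team alone.

Take a prime $q\in[K^4,2K^4]$, and give the teams distinct labels $t\in\mathbb F_q$. The game has one *copy* of the base network, with its residents and hubs, for each of the $q^3$ polynomials $f$ of degree at most $2$ over $\mathbb F_q$. The copies share only $r$.

For each team $t$ and each $a\in\mathbb F_q$ we create an *instance* of the team, with one helper per role. These helpers *serve* the copies with $f(t)=a$. The exception is scout $1$ of each level, a single helper who serves all copies. Note that two distinct copies agree on at most two labels.

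An instance with more than one member has its own path $v,v',r$, with edge costs $2A$ and $2\varphi$. Here $\varphi$ is the threshold of its builder; if it has none, then $\varphi=0$ and $v'=r$. The *home* of the first two members is $v$, and that of the builder is $v'$. The home of a lone scout is $r$.

Each helper is located at her own node. It is joined to her home by an edge of cost $R=4qK^2$. It is also joined to each of her entry points, in each copy she serves, by an edge of cost $R$ plus a *fee*. If her threshold is $\theta$, the fee is as follows.

| Lone scout | Other head | Second member | Builder |
|---|---|---|---|
| $-\theta$ | $A+2\varphi/3-\theta$ | $2A+\varphi-\theta$ | $\varphi$ |

All fees have absolute value at most $K$. A helper is *at home* if her first edge leads to her home, and is *out* otherwise. Her *outside cost* is what she pays after her first edge. She is *released* if she is a head or her predecessor in her team is out.

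**Lemma 4.1.** *The following hold in every NE, for every level.*

(a) *No path enters the node of a helper.*

(b) *Only released helpers are out. A released helper is out if some walk from one of her entry points to $r$ has price below her threshold.*

(c) *A helper who is out, and has no successor out, has outside cost at most her threshold. A probe who is out has outside cost at most her limit.*

(d) *The users of a hub have ranks $1,\dots,i$ for some $i$. At most one scout hub is in use; call its copy* selected. *Every helper who is out serves the selected copy. In particular, at most one helper per role is out, and none is out if no scout is.*

*Proof.* (a) Suppose otherwise. In the tree given by Lemma 2.1, take an edge that enters a helper's node and is preceded by no other such edge. Its users are helpers and residents of at most one copy, so there are at most $2qK$ of them. Each pays more than $K$ for this edge. But its tail has a path to $r$ of length at most $K$, a contradiction.

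(b), (c) Subtract $R$ from every helper's cost. At home, the members of a team pay the following.

- A lone scout pays $0$. Any other head pays between $A+2\varphi/3$ and $2A+2\varphi$, the former when her whole team is at home.
- A second member pays at most $A+\varphi$ if the head is at home. This is less than her fee, since $\theta<A$. Otherwise she pays $2A+\varphi$, or $2A+2\varphi$ if the builder is out.
- A builder pays at most $\varphi$ if her sensor is at home, which is less than her cost when out. Otherwise she pays $2\varphi$.

Comparing these amounts with the fees gives both claims. It also shows that an outside cost never exceeds the threshold by more than $A+2\varphi$.

(d) At most one helper of each rank can use a given hub. Suppose that its highest rank is $i$ and it has fewer than $i$ users. The outside cost of that helper then exceeds her threshold by at least $9$ for a clerk, and by at least $9\Lambda$ for a scout. Both are impossible.

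Scout $1$ is unique, so at most one scout hub is in use. By (b), clerks of rank at most $3$ who are out serve the selected copy. A clerk of higher rank shares her hub with all three, so her copy agrees with the selected copy on three labels and equals it. The claim for probes and builders follows from (b). ∎

## 5 Price of Stability

**Theorem 5.1.** *The PoS of undirected multicast games with $n$ agents is $\Theta(\log\log n)$.*

The upper bound is Theorem 1 of [13], stated in Section 1.2. The lower bound rests on the following description of all equilibria.

**Theorem 5.2.** *In every NE of the game of Section 4, all helpers are at home and every group follows its chord.*

*Proof of Theorem 5.1.* Let $\lambda$ be the length of the line. By Theorem 5.2 and Lemma 3.2, every NE costs at least $0.44J\lambda q^3$.

There are at most $qK$ helpers. If they stay at home and the residents use the lines, the cost is at most
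$$q^3(\lambda+1)+qK(R+K)\le q^3(\lambda+2).$$
Hence the PoS is at least $0.4J$.

The game has at most $K^{14}$ agents, and $\log\log K=O(J)$. Given $n$, take the largest $J$ with $K^{14}\le n$. Place the remaining agents at a new node joined only to $r$, by an edge of cost $1$. ∎

We prove Theorem 5.2 by downward induction on the level. Fix a NE and a level $j$, and assume the statement for all higher levels. Then a path that reaches $T$ follows $T$ to the root, at price at most $D/k_{j+1}\le D/M$.

Call the residents and helpers of lower levels *light*. By Lemma 4.1(d), at most $\kappa$ light agents use any copy. From now on, names of roles refer to level $j$. A copy that is not selected contains at most six helpers of level $j$, since they belong to at most two teams.

### 5.1 Where Probes Can Enter

**Lemma 5.3.** *All probes and clerks who are out are in the selected copy. If some probe is out, or $m$ scouts are out, then $W$ clerks are out.*

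*Proof.* By (P1), the path of a probe has load at least $k+10\kappa$ somewhere in her cell. So at least $9\kappa$ helpers of level $j$ use that cell, and its copy is selected.

Let $Z$ be the number of helpers in a given copy, excluding clerks of level $j$. As the $i$-th user of the hub, clerk $i$ has outside cost $\Lambda/i+1/(n_0+i+Z)$. This is below her threshold if $Z>5\kappa$, and above it if $Z<5\kappa$.

In a copy that is not selected, $Z<5\kappa$. The last clerk there would have rank at most $2$ and hence no successor, which contradicts Lemma 4.1(c).

Under either hypothesis of the second claim, scouts $1,\dots,4$ are out and $Z>5\kappa$ in the selected copy. The first missing clerk would then be released and would enter. ∎

A *heavy path* is the path of a group of level $j$ or of a builder. It has load at least $k$ at every field point outside the stubs. For a builder this follows from (P2) and Lemma 2.1, because she first traverses a stub of length $1$.

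Call a point *fed* if it lies on the path of a probe. A probe who is out is *first* if no other probe passes through the point where she enters. Every fed point lies on the path of a first probe.

**Lemma 5.4.** *Every probe who is out enters on a heavy path.*

*Proof.* It suffices to consider a first probe, say of width $w$. Suppose that no heavy path passes through her entry point. There are at most $101\kappa$ light agents and scouts. By (P3), the load at distance $s\le kw$ along her path is at most $101\kappa+1+s/w$. Her outside cost is therefore at least
$$\int_0^{kw}\frac{ds}{101\kappa+1+s/w}\ \ge\ w\ln\frac{k}{102\kappa}\ >\ (1-\varepsilon/2)wL.$$
This exceeds her limit. ∎

The next lemma shows that a single probe draws a large load onto almost all of her crossing.

**Lemma 5.5.** *Suppose that some probe is out. Then the following hold in the selected copy.*

(a) *Each first probe enters on a crossing of a heavy path. The start of this crossing is not fed, and the load is at least $M$ from distance $2$ after the start.*

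(b) *The path from a fed point of $B$ has price at most $D/M$.*

(c) *If the path of a builder contains a crossing, then the end of that crossing is fed.*

*Proof.* By Lemma 5.3, all probes who serve the selected copy are released.

We first show that if an inner rider is out, then so are both her neighbors. Let $\theta=d/\nu$ be her threshold, and let $\sigma=\sum c_e/x_e\le\theta$ be her outside cost. By the Cauchy–Schwarz inequality, the price of her path for a newcomer is
$$\sigma-\sum\frac{c_e}{x_e(x_e+1)}\ \le\ \sigma-\frac{\sigma^2}{2D}\ \le\ \theta-\frac1{2D\nu^2}.$$
A neighbor enters at distance $\Delta\le5D/(L\nu)$. By Lemma 5.4, she pays at most $\Delta/k$ to reach this path. Her threshold is at least $\theta-\Delta/k-1/(D^3\nu^2)$. Since $\nu\le kD^2$,
$$\frac{2\Delta}k+\frac1{D^3\nu^2}<\frac1{2D\nu^2},$$
so she is out.

Thus, if one inner rider of a station is out, all of them are. The remaining riders on the side toward which the path continues are then out as well, by induction. Indeed, rider $i$ has price at most $D/|i|<1/\nu_i$. So the load after the station is at least $M$.

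(a) Let $x\in B$ be the start of the crossing given by Lemma 5.4. It is not fed, because the probe is first. For the same reason she is not an inner rider, so by (P2) she pays at most $1/(kD)$.

Suppose that she enters at distance at least $3/2$ from $x$ along the crossing. The preceding subpath of length $1/2$ contains a station. Its central rider has price at most $1/(2k)+1/(kD)<1/(k+10\kappa)$, and so is out. This contradicts the probe being first.

Hence she enters within distance $3/2$ of $x$. The following subpath of length $1/2$ contains a station whose central rider is out, and (a) follows.

(b) This follows from (a), since crossings have length at least $10$.

(c) By (P2), the central rider of any station on the crossing has price below her threshold. ∎

### 5.2 Rebuilding the Chord

The key lemma shows that a detour carrying a probe cannot be stable.

**Lemma 5.6.** *No probe is out.*

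*Proof.* Suppose otherwise. Take a first probe, let $x\in B$ be the start of her crossing, and let $P$ be the path that leaves $x$. Let $p$ be the foot of $B$. Let $z$ be the highest fed point of $B$ below $x$, or $z=p$ if there is none.

Probes do not enter on $B$, so $z$ is a node. No point of the part $(z,x]$ of $B$ is fed, and the path from $z$ has price at most $D/M$. We show that all builders of $(z,x]$ descend along $B$ to $z$. This is a contradiction, since the builder who enters at $x$ must follow $P$.

*Step 1: the builders of $(z,x]$ are released, and so are the relay builders if $z=p$.*

The path $P$ avoids the interior of $(z,x]$. So one of its crossings starts at a point $x_1$ with $h(x_1)\ge h(x)$ and ends at height at most $h(z)$. On the last stub of this crossing, $\Psi\le(1+2\varepsilon)h(z)$.

Let $y$ be the point of the crossing at distance $3$ from $x_1$. We claim that $\Psi(y)\ge(1+2\varepsilon)h(x_1)+1$. The direct path back to $x_1$ has unreserved length more than $1$. Any other path from $y$ to a point $x'\in B\cup T$ completes a crossing from $x_1$. By Lemma 3.2, its unreserved length is at least $(1+2\varepsilon)|h(x_1)-h(x')|+5$. The claim follows.

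By (4.1) and continuity, each of the relevant sensors has an entry point on $P$ after $y$. By Lemma 5.5 its price is at most $D/M$, which is below her threshold. So these sensors are out.

*Step 2: if $z=p$, the price from $p$ in the selected copy is smaller, by more than $K^{-3}$, than the cost from $p$ in any other copy.*

For a segment $e$ of $T$, let $n_e$ count the residents of levels above $j$ who use it. This number is the same in all copies. For $y\in T$, let
$$\sigma(y)=\sum c_e/n_e\qquad\text{and}\qquad S(y)=\sum c_e/n_e^2,$$
with sums over the path from $y$ to $r$.

A copy that is not selected has at most $Dk$ further agents. So the cost from $y$ there is at least $\sigma(y)-DkS(y)$. In the selected copy, if $N_1$ helpers pass through a point $y'$ of the path from $y$, then the price from $y$ is at most $\sigma(y)-N_1S(y')/2$.

Let $o=y_0,y_1,\dots,y_s=p$ be the cut points between $o$ and $p$. We have $S(y_a)\le5\rho S(y_{a-1})$. Indeed, the lowest piece of a chord contributes less than $K^{-3}<S(o)$. Any other piece is at most $\rho$ times as long as the part of its chord below it, and $n_e$ varies by a factor of at most $2$ on a chord.

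The relay builders are out, since their price is at most $D/M$. At least $N_1$ clerks pass through $y_0$, and $N_1/2>5\rho Dk$. By induction on $a$, the relay builders of $y_a$ strictly prefer the selected copy, and so are in it. At $p$ the advantage is thus at least $(N_1/2-Dk)S(p)>K^{-3}$.

*Step 3: the builders descend.*

Let $b$ be the lowest builder of $(z,x]$ who does not descend to $z$ in the selected copy. Let $h$ be her height. Let her piece have length $\ell$ and $N$ builders. A piece of length $\ell'$ with $N'$ descending builders has price at most $\ell'H_{N'}/N'$, and lower pieces have $N'\ge D^{300}N$. So the price for $b$ of descending to $z$ and continuing to $r$ is at most
$$\frac{\ell H_N+D^{-100}}N.\tag{5.1}$$
This is below her threshold, so she is out.

Suppose that she is in another copy. Loads in her cell there are at most $2k$, so by (P2) she travels less than distance $1$ in it. Hence $h<1$, $z=p$, and she descends to $p$, paying at least $h/(2k)$ on the way. The top of her piece has height at most $(\rho+1)h+K^{-3}$. So the same descent in the selected copy has price at most
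$$\frac{2L}{N_1}\big((\rho+1)h+K^{-3}\big)\le\frac h{2k}+K^{-3}.$$
By Step 2 she gains by switching copies, a contradiction.

Thus $b$ is in the selected copy. She moves up $B$ and leaves it through a stub at a node $\hat x\in(z,x]$. Let $U\ge1$ count the builders of her piece from $b$ upward.

No path reaches her entry point from below. Such a path would pass upward through the entry point of a descending builder, contrary to Lemma 2.1, or through $z$, which is fed or lies in $T$. Light agents join $B$ only at cut points. Therefore $b$ pays at least $\ell H_{U-1}/N$ in her piece.

Now consider the stub. No probe uses it, since $\hat x$ is not fed. By Lemma 5.5(c), no builder reaches it through the field. Its users are therefore among the $U$ builders, the builders of higher pieces, the group, the light agents and the scouts. Its load is at most $U+F$, where $F=N/D^{299}$.

Since $b$ does not gain by descending, (5.1) gives
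$$\frac1{U+F}\le\frac{H_N-H_{U-1}}{5N}+\frac{D^{-100}}N.$$
If $U\ge F$, the left side is at least $1/(2U)$. The right side is smaller, because $H_N-H_{U-1}\le N/U$. If $U<F$, the left side exceeds $D^{299}/(2N)$, while the right side is at most $D^{101}/N$. Both cases are impossible. ∎

### 5.3 Completing the Induction

*Proof of Theorem 5.2.* By Lemma 5.6, no probe and no builder of level $j$ is out. Suppose that some scouts are out, and consider the stub of their hub. There are two cases.

1. *The group of the cell does not use this stub.* The last scout travels distance at least $1/2$ with load at most $101\kappa$, so her outside cost exceeds her threshold. By Lemma 4.1(c) she has a successor who is out. Hence at most four scouts are out, and some clerk is out. Then $Z<5\kappa$ in the proof of Lemma 5.3. The last clerk exceeds her threshold and has no successor out, a contradiction.

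2. *The group uses this stub.* Its path has price at most $D/k$, so all $m$ scouts are out. By Lemma 5.3 the riders are released.

   Let $x'$ be the end of the group's last crossing. Take the central rider of a station on this crossing within distance $3/2$ of $x'$. From her entry point, the group goes to $x'$ and then, unless $x'\in T$, down $B$. By Lemma 3.2 this is a shortest path to $T$, since a path in the other direction has length at least $h(x')+8$. Let $d$ be its length.

   The scouts use this path at least from the midpoint of its stub, and hence on at least a third of its length. The rider's price is therefore at most
   $$\frac{2d}{3k}+\frac d{3(k+100\kappa)}+\frac D{k_{j+1}}<\frac d{k+10\kappa}.$$
   So she is out, contrary to Lemma 5.6.

We conclude that no scout is out, so all helpers of level $j$ are at home. If a group of level $j$ used a stub in any copy, scout $1$ would have an entry of price below her threshold. Hence no such group uses a stub, and each follows its chord. ∎

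## 6 Extensions

**Distinct locations and network size.** Move each agent to a new leaf attached to her node, using edges of total cost $1$. This preserves the equilibria, so Theorem 5.1 holds when no two agents share a node. The number of nodes is polynomial in $K$, so the construction also gives a lower bound of $\Omega(\log\log|V|)$.

**Integer costs.** There are finitely many profiles, and each one that is not a NE has a strictly improving deviation. A sufficiently small perturbation of the costs therefore creates no new NE. The costs may thus be taken rational and, after scaling, integral.
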